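\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\e}{\mathrm{e}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title{\bf Cutoff for the bases-exchange walk from a typical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the bases-exchange walk on the spanning trees of any connected simple graph with $n$ vertices and $m\gg n\log n$ edges has a cutoff from almost every initial tree. Whatever the geometry of the graph, the cutoff takes place at time $\frac n2\log m$, in a window of order $n$. We also compute the limit profile. These results extend to matroids and to strongly log-concave measures under a condition on the one-element marginals. The proof uses no symmetry and no knowledge of the eigenfunctions: we show that the transition density is close in $L^2$ to an explicit product over the edges.
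\end{abstract}

\section{Introduction}

The \emph{bases-exchange walk} on a connected graph is the following Markov chain on its spanning trees. At each step, we delete a uniform edge of the current tree and add an edge chosen uniformly among those which reconnect the two pieces, the deleted edge included. The same rule defines a walk on the bases of any matroid. Its transition matrix $P$ is reversible for the uniform measure $\mu$, and we write
\[
d_x(k)=\big\|P^k(x,\cdot)-\mu\big\|_{\mathrm{TV}}
\]
for the distance to equilibrium after $k$ steps from $x$. A sequence of chains has a \emph{cutoff} \cite{AD} if this distance falls from near $1$ to near $0$ during a period which is negligible compared with the mixing time.

Feder and Mihail \cite{FM} proved rapid mixing for balanced matroids, which include the graphic ones. The case of all matroids was settled by Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}, building on work of Kaufman and Oppenheim \cite{KO}. In rank $r$, Cryan, Guo and Mousa \cite{CGM} then bounded the mixing time by $r(\log\log(1/\min\mu)+O(1))$, and Anari, Liu, Oveis Gharan, Vinzant and Vuong \cite{ALOVV} bounded it by $O(r\log r)$. This order cannot be improved in general.

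These bounds do not determine the leading constant or decide whether there is a cutoff. To our knowledge, the answer was available in two situations only. The first is that of exactly solvable chains: uniform matroids give the Bernoulli--Laplace urn \cite{DS,LL,OS}, and partition matroids give product chains \cite{BLY}. The second is when $\E|x\cap X|=r^{o(1)}$ for some basis $x$, where $X$ has law $\mu$, as happens for the complete graph. The coupon collector lower bound $(1-o(1))r\log r$ then applies and can be compared with \cite{CGM}.

Here we answer both questions, for a typical starting point, on all simple graphs whose average degree is large compared with $\log n$. We assume neither regularity nor expansion. Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:graphs}
Let $G_n$ be a connected simple graph with $n$ vertices and $m=m_n$ edges, where $m/(n\log n)\to\infty$, and let $X$ be a uniform spanning tree of $G_n$. Consider nonnegative integers $k_n=\frac n2\log m+c_n n$. Then, in probability,
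\[
d_X(k_n)\longrightarrow
\begin{cases}1&\text{if }c_n\to-\infty,\\ 0&\text{if }c_n\to+\infty.\end{cases}
\]
If moreover the maximum degree of $G_n$ is $o(\sqrt m)$ and $c_n\to c\in\mathbb R$, then, in probability,
\[
d_X(k_n)\longrightarrow 2\Phi\big(\e^{-c}/2\big)-1 .
\]
\end{theorem}

For instance, all connected regular graphs of degree $n^{\gamma+o(1)}$, with $0<\gamma<1$, have a cutoff at time $(\frac{1+\gamma}2+o(1))\,n\log n$, with the same Gaussian profile. At that time, a polynomial number of the initial edges have never been deleted. The theorem also shows that the worst-case mixing time is at least $\frac n2\log m-O(n)$.

\paragraph{Matroids and strongly log-concave measures.}
Theorem \ref{thm:graphs} is a case of a more general statement. Let $E$ be a set with $m$ elements, let $\mu$ be a probability measure on the subsets of $E$ of size $r\geq1$, and let $X$ have law $\mu$. The measure is \emph{strongly log-concave} if the polynomial
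\[
g_\mu(z)=\E\prod_{e\in X}z_e
\]
and all its nonzero iterated partial derivatives are log-concave on $(0,\infty)^E$. Examples are the uniform measure on the bases of a matroid and determinantal measures of fixed size \cite{ALOV,BH}. In this setting, the walk deletes a uniform element of the current set and then samples from $\mu$ conditioned to contain the $r-1$ remaining elements. We put $p_e=\P(e\in X)$.

We consider a sequence of such measures with $m\to\infty$, and omit its index from the notation. We make two assumptions:
\begin{itemize}
\item[(A1)] $r\log m=o(m)$;
\item[(A2)] the measures $\frac1m\sum_{e\in E}\delta_{\sqrt m\,p_e}$ converge weakly on $[0,\infty]$ to a measure $\nu$ with $\nu(\{0\})=0$.
\end{itemize}
For $\sigma>0$, let $\Lambda_\sigma$ be a positive random variable such that, for $0\leq s\leq 2$,
\begin{equation}\label{eq:mellin}
\E[\Lambda_\sigma^s]=\exp\Big(\int H_s\,\mathrm d\nu\Big),
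\qquad\text{where}\quad
H_s(a)=a^2\Big[\Big(1+\frac\sigma a\Big)^s-1-\frac{s\sigma}a\Big]
\end{equation}
and $H_s(\infty)=s(s-1)\sigma^2/2$. Up to an additive constant, $\log\Lambda_\sigma$ is a Gaussian variable of variance $\sigma^2\nu(\{\infty\})$ plus the compensated sum of $\log(1+\sigma/a)$ over an independent Poisson process of intensity $a^2\nu(\mathrm da)$ on $(0,\infty)$.

\begin{theorem}\label{thm:general}
Consider strongly log-concave measures satisfying \textup{(A1)} and \textup{(A2)}. Let $c\in\mathbb R$ and $k=\frac r2\log m+cr+o(r)$. Then, in probability,
\[
d_X(k)\longrightarrow\Psi_\nu(\e^{-c}),\qquad\text{where}\quad\Psi_\nu(\sigma)=\E\big[(1-\Lambda_\sigma)_+\big].
\]
Moreover, $\Psi_\nu(\sigma)$ tends to $0$ as $\sigma\to0$ and to $1$ as $\sigma\to\infty$.
\end{theorem}

Thus the whole profile depends on $\mu$ only through its one-element marginals. When $\nu$ is a point mass, it is given by
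\begin{equation}\label{eq:profiles}
\Psi_{\delta_\infty}(\sigma)=2\Phi(\sigma/2)-1,\qquad
\Psi_{\delta_a}(\sigma)=\big\|\mathrm{Poisson}(a^2+a\sigma)-\mathrm{Poisson}(a^2)\big\|_{\mathrm{TV}} .
\end{equation}
The first formula applies to every matroid with $r\log r\ll m\ll r^2$ whose automorphisms act transitively on the elements. The second one applies to the spanning trees of the complete graph, with $a=\sqrt2$.

Limit profiles are often obtained from explicit eigenfunctions \cite{Tey,NO}, which are not available here. Instead, we write down a candidate $W$ for the transition density, namely the density that we would have if the elements entered and left independently. Log-concavity gives the moments of $W$ (Section \ref{sec:kernel}). The eigenvalue count of \cite{KO,ALOV} bounds the norm of the true density from above, and a one-step computation bounds its scalar product with $W$ from below. These estimates match, so the two densities are close (Section \ref{sec:comparison}). The principle of identifying a density by exhausting its second moment is that of small subgraph conditioning, due to Robinson and Wormald \cite{RW} and Janson \cite{Jan}. Both theorems are deduced in Section \ref{sec:profile}.

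As in \cite{BLPS}, our statements concern typical starting points. We do not prove cutoff from the worst starting tree, nor on graphs with $O(n\log n)$ edges. We return to these restrictions at the end of the paper.

\section{A product kernel}\label{sec:kernel}

In this section, we define the candidate density and compute its moments. Until Section \ref{sec:trees}, we work under the assumptions of Theorem \ref{thm:general}. We identify a subset $x$ of $E$ with its indicator vector $(x_e)_{e\in E}$, and sums over $x$ or $y$ run over the support of $\mu$.

\subsection{Definition of the kernel}

We first discard the few elements whose marginal is too small or too large. Set
\[
\eta=(r/m)^{1/4},\qquad E'=\big\{e\in E:\ \eta/\sqrt m\leq p_e\leq\eta\big\}.
\]
By (A1), $\eta\to0$. Since $\sum_ep_e=r$, at most $r/\eta=o(m)$ elements have $p_e>\eta$. By (A2), only $o(m)$ elements have $\sqrt m\,p_e<\eta$. Hence $|E'|\sim m$. Assumption (A2) also implies that the mean $r/\sqrt m$ of the numbers $\sqrt m\,p_e$ is bounded away from zero, so that
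\begin{equation}\label{eq:mr}
m=O(r^2).
\end{equation}

For $e\in E'$ and $u\in\{0,1\}$, let
\[
\xi_e(u)=\frac{u-p_e}{\sqrt{p_e(1-p_e)}}.
\]
This function has mean $0$ and variance $1$ under the Bernoulli law of parameter $p_e$, and
\begin{equation}\label{eq:values}
\xi_e(1)^2=\frac{1-p_e}{p_e},\qquad \xi_e(0)\xi_e(1)=-1,\qquad \xi_e(0)^2=\frac{p_e}{1-p_e}.
\end{equation}
We fix $\sigma>0$, put $\rho=\sigma/\sqrt m$, and define
\[
W(x,y)=\prod_{e\in E'}\big(1+\rho\,\xi_e(x_e)\,\xi_e(y_e)\big).
\]
We always take $m$ so large that $\rho\leq1/2$ and $\eta\leq1/2$. In particular $W>0$.

\begin{prop}\label{prop:moments}
For every $\sigma>0$ and $s\in[0,2]$, the function $\varphi_s(x)=\sum_y\mu(y)W(x,y)^s$ satisfies
\[
\varphi_s(X)\longrightarrow\exp\Big(\int H_s\,\mathrm d\nu\Big)\quad\text{in }L^1 .
\]
For $s=2$, the limit is $\e^{\sigma^2}$. We also have
\begin{equation}\label{eq:diag}
\E\prod_{e\in E'}\big(1+\rho^2\xi_e(X_e)^2\big)\longrightarrow\e^{\sigma^2}.
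\end{equation}
\end{prop}

\subsection{Moments of the kernel}

The upper bound in Proposition \ref{prop:moments} comes from the next lemma, which compares $\mu$ with the product measure having the same marginals. We write $h(z)=z-1-\log z$. This function is nonnegative, vanishes only at $1$, and satisfies $h(z)\leq(z-1)^2$ for $z\geq1/2$.

\begin{lemma}\label{lem:product}
For $e\in E'$, let $f_e:\{0,1\}\to(0,\infty)$ and $\bar f_e=\E f_e(X_e)$. Then
\[
\E\prod_{e\in E'}f_e(X_e)\leq\Big(\prod_{e\in E'}\bar f_e\Big)\exp\Big(\sum_{e\in E'}h\big(\bar f_e/f_e(0)\big)\Big).
\]
\end{lemma}

\begin{proof}
The concave function $\log g_\mu$ vanishes at $(1,\dots,1)$, where its gradient is $(p_e)_{e\in E}$. Therefore $g_\mu(z)\leq\exp\big(\sum_ep_e(z_e-1)\big)$ on $(0,\infty)^E$. Take $z_e=f_e(1)/f_e(0)$ on $E'$ and $z_e=1$ elsewhere. Since $p_e(z_e-1)=\bar f_e/f_e(0)-1$ for $e\in E'$, the expectation is at most
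\[
\prod_{e\in E'}f_e(0)\exp\big(\bar f_e/f_e(0)-1\big),
\]
which is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
Sums and products over $e$ run over $E'$, and implicit constants depend only on $\sigma$. Define
\begin{align*}
K_e(u,v)&=\big(1+\rho\,\xi_e(u)\xi_e(v)\big)^s,\\
\bar K_e(u)&=p_eK_e(u,1)+(1-p_e)K_e(u,0),\\
\alpha_e&=p_e\bar K_e(1)+(1-p_e)\bar K_e(0),
\end{align*}
and set
\[
A=\prod_e\alpha_e,\qquad U(x)=\prod_e\frac{\bar K_e(x_e)}{\alpha_e}.
\]
We shall compute the limit of $A$ and then show that $\varphi_s(X)/A\to1$ in $L^1$.

\emph{The factors.} The function $R(z)=(1+z)^s-1-sz$ has $|R''|\leq8$ on $[-1/2,\infty)$. On this interval we therefore have $|R(z)|\leq4z^2$ and $|R'(z)|\leq8|z|$. As $\xi_e$ has mean $0$ and variance $1$, it follows that
\[
|\bar K_e(u)-1|\leq4\rho^2\xi_e(u)^2,\qquad|\alpha_e-1|\leq4\rho^2 .
\]
Put $\theta=\rho/\eta$, so that
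\[
r\theta^2=\sigma^2(r/m)^{1/2}\longrightarrow0 .
\]
We have $\rho\leq\theta$, and the definition of $E'$ gives $\rho^2\leq\sigma\theta p_e$. Using \eqref{eq:values}, we obtain
\begin{equation}\label{eq:sizes}
K_e(1,0),\ \bar K_e(1)=1+O(\theta)
\qquad\text{and}\qquad
K_e(0,0),\ \bar K_e(0),\ \alpha_e=1+O(\theta p_e).
\end{equation}
The linear terms cancel in $\alpha_e$, so that more precisely
\begin{align*}
\alpha_e-1&=p_e^2\,R\Big(\frac\rho{p_e}-\rho\Big)+2p_e(1-p_e)R(-\rho)+(1-p_e)^2R\Big(\frac{\rho p_e}{1-p_e}\Big)\\
&=p_e^2R(\rho/p_e)+O(\rho^2p_e)\;=\;\frac1mH_s(\sqrt m\,p_e)+O(\rho^2p_e).
\end{align*}
The function $H_s$ is bounded and continuous on $(0,\infty]$. Since $|E'|\sim m$ and $r\rho^2\to0$, assumption (A2) yields
\begin{equation}\label{eq:A}
\log A\longrightarrow\int H_s\,\mathrm d\nu .
\end{equation}

\emph{Upper bound.} Fix $x$ and apply Lemma \ref{lem:product} with $f_e=K_e(x_e,\cdot)$. By \eqref{eq:sizes}, the term $h(\bar f_e/f_e(0))$ is $O(\theta^2)$ if $e\in x$ and $O(\theta^2p_e^2)$ otherwise. The sum of these terms is $O(r\theta^2)$. Hence there is a constant $C$ such that, for all $x$,
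\begin{equation}\label{eq:upper}
\varphi_s(x)\leq\e^{Cr\theta^2}A\,U(x).
\end{equation}
Next, apply the lemma with $f_e=\bar K_e/\alpha_e$, for which $\bar f_e=1$ and $f_e(0)=1+O(\theta p_e)$. This gives $\E U(X)\leq1+o(1)$. For the same functions, \eqref{eq:sizes} gives $\E(f_e(X_e)-1)^2=O(\theta^2p_e)$, whence
\[
\E\log U(X)=-\sum_e\E\,h\big(f_e(X_e)\big)=O(r\theta^2).
\]
Together, these two estimates show that $\E\,h(U(X))\to0$. Thus $U(X)\to1$ in probability. Since $U\geq0$ and $\E U(X)\leq1+o(1)$, we conclude that
\begin{equation}\label{eq:U}
U(X)\longrightarrow1\quad\text{in }L^1.
\end{equation}

\emph{Lower bound.} The $2\times2$ matrix $\big(1+\rho\,\xi_e(u)\xi_e(v)\big)_{u,v}$ is positive semidefinite and has positive entries. Raising its entries to the power $s\geq0$ keeps the determinant nonnegative, so $K_e$ is positive semidefinite too. The Cauchy--Schwarz inequality for the form $K_e$, with one of the vectors equal to $(1-p_e,p_e)$, reads
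\[
K_e\succeq\alpha_e^{-1}\bar K_e\bar K_e^{\mathsf T}\succeq0 .
\]
Such inequalities are preserved by tensor products. We take the tensor product over $e\in E'$ and evaluate both quadratic forms at the vector of $\mathbb R^{\{0,1\}^{E'}}$ given by the law of $(X_e)_{e\in E'}$. The result is
\begin{equation}\label{eq:lower}
\E\varphi_s(X)\geq A\,\big(\E U(X)\big)^2 .
\end{equation}

\emph{Conclusion.} The variable $\e^{Cr\theta^2}U(X)-\varphi_s(X)/A$ is nonnegative by \eqref{eq:upper}, and its mean tends to $0$ by \eqref{eq:U} and \eqref{eq:lower}. Therefore $\varphi_s(X)/A\to1$ in $L^1$, and \eqref{eq:A} gives the first claim. For $s=2$, we have $H_2\equiv\sigma^2$ and $\bar K_e(u)=1+\rho^2\xi_e(u)^2$. The left side of \eqref{eq:diag} is then $A\,\E U(X)$, which tends to $\e^{\sigma^2}$.
\end{proof}

We record a consequence for the next section. For $S\subseteq E'$ and $j\geq0$, let
\[
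\xi_S(x)=\prod_{e\in S}\xi_e(x_e),\qquad D_j(x)=\sum_{S\subseteq E',\,|S|=j}\xi_S(x)^2,\qquad M_j=\E D_j(X).
\]

\begin{lemma}\label{lem:Mj}
For every fixed $j\geq0$, we have $M_j\sim m^j/j!$.
\end{lemma}

\begin{proof}
The set $E'$ does not depend on $\sigma$. Hence \eqref{eq:diag} says that the polynomials $\sum_jM_j(z/m)^j$ converge to $\e^z$ for every $z>0$. Their coefficients are nonnegative, so they are locally bounded on $\mathbb C$. By Vitali's theorem they converge locally uniformly, and so their coefficients converge.
\end{proof}

\section{Comparison of the walk with the product kernel}\label{sec:comparison}

From now on, $k=\frac r2\log m+cr+o(r)$ and $\sigma=\e^{-c}$. By (A1) and \eqref{eq:mr},
\begin{equation}\label{eq:time}
\e^{-k/r}\sim\rho,\qquad k/m\to0,\qquad k/r^2\to0 .
\end{equation}
Let $Q(x,y)=P^k(x,y)/\mu(y)$ be the transition density. We use the scalar product of $L^2(\mu)$ for functions of one set, and that of $L^2(\mu\otimes\mu)$ for kernels.

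\begin{prop}\label{prop:L2}
We have $\|Q-W\|\to0$.
\end{prop}

In other words, within the cutoff window, the likelihood of the current set is asymptotically a function of its intersection with the initial one. We prove this by expanding the square, and the next two lemmas control the terms which involve $Q$. Both use that $P$ is self-adjoint with spectrum in $[0,1]$. This follows from the identity
\[
\langle f,Pf'\rangle=\frac1r\sum_F\frac{\big(\sum_{x\supset F}\mu(x)f(x)\big)\big(\sum_{y\supset F}\mu(y)f'(y)\big)}{\P(F\subset X)},
\]
where $F$ runs over the sets of size $r-1$ with $\P(F\subset X)>0$.

\begin{lemma}\label{lem:trace}
We have $\|Q\|^2\leq\exp(m\e^{-2k/r})=\e^{\sigma^2}+o(1)$.
\end{lemma}

\begin{proof}
We use \cite[Theorem 1.1]{ALOV}. It states that if $\mu$ is a strongly log-concave measure on the $r$-subsets of an $m$-set, then for each $0\leq j\leq r-1$, the matrix $P$ has at most $\binom mj$ eigenvalues larger than $1-(j+1)/r$, counted with multiplicity. Each positive eigenvalue lies in one of the intervals $(1-(j+1)/r,\,1-j/r]$. By reversibility,
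\[
\|Q\|^2=\operatorname{tr}P^{2k}\leq\sum_{j=0}^{r-1}\binom mj\Big(1-\frac jr\Big)^{2k}\leq\exp\big(m\e^{-2k/r}\big).\qedhere
\]
\end{proof}

The functions $\xi_S$ are in general neither orthogonal nor eigenfunctions. Nevertheless, on average over $S$ of a given size, they decay no faster than eigenfunctions with eigenvalue $1-|S|/r$.

\begin{lemma}\label{lem:memory}
For every fixed $j\geq0$,
\[
\sum_{S\subseteq E',\,|S|=j}\langle\xi_S,P^k\xi_S\rangle\geq(1-o(1))\,\frac{(m\rho)^j}{j!}.
\]
\end{lemma}

\begin{proof}
The case $j=0$ is trivial, so let $j\geq1$. All sums over $S$ below run over the subsets of $E'$ of size $j$. Consider one step from $x$ to $y$, in which $e$ is deleted and $f$ is added, and put
\[
\Delta_S=\xi_S(x)^2-\xi_S(x)\xi_S(y).
\]
This vanishes if $f=e$, or if $S$ contains neither $e$ nor $f$. When $f\neq e$, the remaining cases are given by \eqref{eq:values}:
\begin{itemize}
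\item if $e\in S$ and $f\notin S$, then $\Delta_S=\xi_S(x)^2+\xi_{S\setminus\{e\}}(x)^2$;
\item if $e\notin S$ and $f\in S$, then $\Delta_S=(1-p_f)^{-1}\xi_{S\setminus\{f\}}(x)^2\leq2\,\xi_{S\setminus\{f\}}(x)^2$;
\item if $e\in S$ and $f\in S$, then $\Delta_S=\xi_S(x)^2-\xi_{S\setminus\{e,f\}}(x)^2\leq\xi_S(x)^2$.
\end{itemize}
Summing over $S$, we get a bound which does not depend on the added element:
\[
\sum_S\Delta_S\leq\sum_{S\ni e}\xi_S(x)^2+3D_{j-1}(x).
\]
The deleted element is uniform in $x$, so it belongs to a given $S$ with probability at most $j/r$. We average over the step and over $x$ with law $\mu$. By Lemma \ref{lem:Mj},
\begin{equation}\label{eq:dirichlet}
\sum_S\langle\xi_S,(I-P)\xi_S\rangle\leq\frac jrM_j+3M_{j-1}\leq\Big(\frac jr+\frac{4j}m\Big)M_j
\end{equation}
for large $m$.

By the spectral theorem, there is a probability measure $\pi_j$ on $[0,1]$ such that
\[
\sum_S\langle\xi_S,P^\ell\xi_S\rangle=M_j\int\lambda^\ell\,\pi_j(\mathrm d\lambda)\qquad\text{for all }\ell\geq0 .
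\]
By \eqref{eq:dirichlet}, its mean is at least $1-j/r-4j/m$, which is positive for large $m$. Jensen's inequality and \eqref{eq:time} give
\[
\int\lambda^k\,\pi_j(\mathrm d\lambda)\geq\Big(1-\frac jr-\frac{4j}m\Big)^k\sim\rho^j .
\]
Another application of Lemma \ref{lem:Mj} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
Expanding the product which defines $W$, we find
\[
\langle Q,W\rangle=\sum_{x,y}\mu(x)P^k(x,y)W(x,y)=\sum_{S\subseteq E'}\rho^{|S|}\langle\xi_S,P^k\xi_S\rangle .
\]
Every term of the last sum is nonnegative. We keep those with $|S|\leq J$, apply Lemma \ref{lem:memory}, and then let $J\to\infty$. Since $m\rho^2=\sigma^2$, this gives $\liminf\langle Q,W\rangle\geq\e^{\sigma^2}$. By Proposition \ref{prop:moments}, $\|W\|^2=\E\varphi_2(X)\to\e^{\sigma^2}$. With Lemma \ref{lem:trace}, we obtain
\[
\limsup\|Q-W\|^2\leq\e^{\sigma^2}-2\e^{\sigma^2}+\e^{\sigma^2}=0 .\qedhere
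\]
\end{proof}

\section{Cutoff and limit profile}\label{sec:profile}

We now pass from the approximation of the density to the total variation distance, and then check the assumptions for spanning trees.

\subsection{Strongly log-concave measures}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Recall that $d_x(k)=\sum_y\mu(y)(1-Q(x,y))_+$, and set
\[
\widetilde d_x=\sum_y\mu(y)\big(1-W(x,y)\big)_+ .
\]
By Proposition \ref{prop:L2}, $\E|d_X(k)-\widetilde d_X|\leq\|Q-W\|\to0$. It is therefore enough to find the limit of $\widetilde d_X$.

By Proposition \ref{prop:moments} and a diagonal argument, there are sets $\mathcal G$ with $\mu(\mathcal G)\to1$ such that
\[
\sup_{x\in\mathcal G}\big|\varphi_s(x)-\E[\Lambda_\sigma^s]\big|\longrightarrow0\qquad\text{for every rational }s\in(0,2].
\]
Take any sequence of points $x\in\mathcal G$, and let $Y$ have law $\mu$. The variables $W(x,Y)$ are bounded in $L^2$, hence tight. By uniform integrability, any subsequential limit in law $\Lambda$ satisfies $\E[\Lambda^s]=\E[\Lambda_\sigma^s]$ for rational $s\in(0,2)$, and then for all $s\in(0,2)$ by continuity. Letting $s\downarrow0$ shows that $\Lambda>0$ almost surely. The Laplace transforms of $\log\Lambda$ and $\log\Lambda_\sigma$ are finite and equal on an open interval, so these variables have the same law.

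Thus $W(x,Y)$ converges in law to $\Lambda_\sigma$, and $\widetilde d_x\to\Psi_\nu(\sigma)$. As the points $x\in\mathcal G$ were arbitrary, $\widetilde d_X\to\Psi_\nu(\sigma)$ in probability.

It remains to find the limits of $\Psi_\nu$. By \eqref{eq:mellin}, $\Lambda_\sigma$ has mean $1$ and variance $\e^{\sigma^2}-1$, so $\Psi_\nu(\sigma)\to0$ as $\sigma\to0$. In the other direction,
\[
1-\Psi_\nu(\sigma)=\E\min(1,\Lambda_\sigma)\leq\E\big[\Lambda_\sigma^{1/2}\big]
=\exp\Big(-\frac12\int a^2\big(\sqrt{1+\sigma/a}-1\big)^2\nu(\mathrm da)\Big),
\]
where the integrand equals $\sigma^2/4$ at $a=\infty$. For each $a\in(0,\infty]$, the integrand increases to infinity with $\sigma$. Hence $\Psi_\nu(\sigma)\to1$ as $\sigma\to\infty$.
\end{proof}

If $\nu=\delta_\infty$, then $\Lambda_\sigma=\exp(\sigma N-\sigma^2/2)$ with $N$ standard normal. This is the likelihood ratio of $\mathcal N(\sigma,1)$ with respect to $\mathcal N(0,1)$. If $\nu=\delta_a$, then $\Lambda_\sigma=\e^{-a\sigma}(1+\sigma/a)^N$ with $N$ of law $\mathrm{Poisson}(a^2)$, which is the likelihood ratio of $\mathrm{Poisson}(a^2+a\sigma)$ with respect to $\mathrm{Poisson}(a^2)$. This proves \eqref{eq:profiles}.

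\subsection{Spanning trees}\label{sec:trees}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Here $r=n-1$ and $\log m\leq2\log n$. Thus (A1) holds, and for fixed $c$ we have $\frac n2\log m+cn=\frac r2\log m+cr+o(r)$.

We claim that (A2) always holds along subsequences. By Kirchhoff's formula \cite[Chapter 4]{LP}, the marginal of an edge $e=\{u,v\}$ is the effective resistance between $u$ and $v$. Identifying all the vertices other than $u$ can only lower this resistance, and the same is true for $v$. Therefore
\begin{equation}\label{eq:resistance}
p_e\geq\frac1{\min(\deg u,\deg v)} .
\end{equation}
If $\sqrt m\,p_e\leq a$, both endpoints of $e$ have degree at least $\sqrt m/a$. There are at most $2a\sqrt m$ such vertices. Since the graph is simple,
\[
\frac1m\,\#\{e:\sqrt m\,p_e\leq a\}\leq2a^2\qquad\text{for all }a>0 .
\]
As $[0,\infty]$ is compact, every subsequence of $(G_n)$ has a further subsequence along which the empirical measures in (A2) converge. By the last display, the limit $\nu$ has no atom at $0$, which proves the claim.

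We work along such a subsequence and use that $d_x(k)$ is nonincreasing in $k$. If $c_n\to-\infty$, Theorem \ref{thm:general} shows that, for all fixed $c$ and $\varepsilon>0$, we have $d_X(k_n)\geq\Psi_\nu(\e^{-c})-\varepsilon$ with probability tending to $1$. Letting $c\to-\infty$ gives $d_X(k_n)\to1$ in probability. In the same way, $d_X(k_n)\to0$ in probability if $c_n\to+\infty$. These limits do not depend on the subsequence, so they hold along the whole sequence.

Finally, if the maximum degree is $o(\sqrt m)$, then \eqref{eq:resistance} gives (A2) with $\nu=\delta_\infty$. The last assertion follows from Theorem \ref{thm:general} and \eqref{eq:profiles}.
\end{proof}

\begin{remark}
Theorem \ref{thm:general} fails for the worst starting point. Take $r$ disjoint blocks, each made of $\lceil\sqrt r\rceil$ elements of weight $1$ and one light element of weight $r^{-2}$. Let $\mu$ pick one element in each block, independently and proportionally to the weights. Then (A1) and (A2) hold with $\nu=\delta_\infty$, and the cutoff from a typical set is at time $(\frac34+o(1))r\log r$. A sample of $\mu$ contains a light element with probability at most $1/r$. But the walk started from the $r$ light elements needs $(1-o(1))r\log r$ steps to delete them all. For uniform spanning trees, we do not know whether the cutoff in Theorem \ref{thm:graphs} holds from the worst initial tree.
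\end{remark}

\begin{remark}
The inequality in Lemma \ref{lem:trace} needs neither (A1) nor (A2), so $\frac r2\log m+O(r)$ steps always suffice from a typical set. The full strength of (A1) is used only to neglect the term $4j/m$ of \eqref{eq:dirichlet} over $k$ steps. A correction of this order does occur: the spectral gap for the uniform matroid is $\frac1r+\frac{r-1}{r(m-r+1)}$. Cutoff on graphs of bounded degree remains open.
\end{remark}

\end{document}
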